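\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[alphabetic]{amsrefs}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
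\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On rational curves on elliptic K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an elliptic K3 surface over an algebraically closed field $k$ of characteristic $p>0$.
We prove that $X$ contains infinitely many rational curves.
This settles the case of isotrivial fibrations in characteristics $2$ and $3$, which was left open by Tayou.
When $k=\ov\FF_p$ and the fibration is not isotrivial, we find a finite field $\FF_q$ such that every finite set of points of a dense open subset of $X$ lies on one irreducible rational curve defined over $\FF_q$.
We also examine a wild isotrivial pencil of Picard number two in characteristic $3$.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Bogomolov and Mumford, every projective K3 surface contains a rational curve, that is, an integral curve of geometric genus zero.
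A well-known conjecture asserts that there are always infinitely many.
After work of Bogomolov--Tschinkel \cite{BT00}, Bogomolov--Hassett--Tschinkel \cite{BHT11} and Li--Liedtke \cite{LL12}, the proof in characteristic zero was completed by Chen--Gounelas--Liedtke \cite{CGL22}, who also treated most cases in positive characteristic.

For elliptic K3 surfaces in characteristic $p>0$ the conjecture was proved by Tayou \cite{Tay20}, provided that the fibration is not isotrivial or that $p\geq5$.
In the isotrivial case his argument, like that of Hassett \cite[Section~9]{Has03} over the complex numbers, estimates the genus of torsion multisections from the list of singular fibres.
In characteristics $2$ and $3$ wild ramification defeats this estimate, since the whole discriminant may be concentrated in one cuspidal fibre.
Tayou raises this case as a problem at the end of his paper.

Over $\ov\FF_p$ much more is expected.
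Bogomolov conjectured in 1981 that every point of a K3 surface over this field lies on a rational curve.
Bogomolov and Tschinkel \cite{BT05} confirmed this for Kummer surfaces, and they used it to produce surfaces that are not uniruled although their algebraic points are connected by rational curves.

In this paper we solve Tayou's problem, and we show that non-isotrivial elliptic K3 surfaces over $\ov\FF_p$ are rationally connected in a strong arithmetic sense.
Elliptic fibrations are not required to have a section, and there is no restriction on $p$.

\begin{thm}[see Theorems~\ref{thm:A} and~\ref{thm:B}]\label{thm:intro}
Let $X$ be a K3 surface over an algebraically closed field $k$ of characteristic $p>0$, equipped with an elliptic fibration $f:X\to\PP^1$.
\begin{enumerate}[\upshape (i)]
\item The surface $X$ contains infinitely many rational curves.
\item Suppose that $k=\ov\FF_p$ and that $f$ is not isotrivial.
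Then there are a model of $X$ over a finite field $\FF_q$ and an open subset $U\subset X$, whose complement is a finite union of rational curves, such that every finite subset of $U(k)$ lies on a geometrically integral rational curve defined over $\FF_q$.
\end{enumerate}
\end{thm}

In (ii) the field $\FF_q$ depends neither on the number of points nor on their fields of definition.
Bogomolov's conjecture for these surfaces is a special case.
We stress that we do not prove either conjecture in full.
We have nothing to say about K3 surfaces without a genus one fibration, and we do not prove (ii) for isotrivial fibrations, except on supersingular surfaces.

As in \cites{BT00,Has03,Tay20}, the rational curves in (i) are images of rational curves on twists of $X$.
The new point is the choice of the twist.
The $\ell$-Selmer group carries a non-degenerate quadratic form, and we twist by a non-isotropic vector.
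Then every torsion multisection of the twist has degree at least $\ell^2$, so no genus has to be computed.

For (ii) we pass to a twist with a second elliptic fibration, and we move a single rational curve by the fibrewise multiplication maps of the two fibrations.
Pairs of fibrations are a familiar tool for potential density; a recent instance is \cite{Gon26}.
To make the curve pass through a given point we need one of its sections to generate the group of points of a suitable fibre.
This is a question of Lang--Trotter type, studied over function fields by Hall and Voloch \cite{HV06}.
We adapt the methods of Gupta--Murty \cite{GM86} and Heath-Brown \cite{HB86}, which show that among many independent candidates only a few can fail.

In the last section we apply (i) to a surface in characteristic $3$ with only one singular fibre and only one genus one fibration.

\section{Rational multisections of elliptic K3 surfaces}\label{sec:multi}

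Let $k$ be an algebraically closed field of characteristic $p>0$, and let $f:X\to\PP^1$ be an elliptic fibration on a K3 surface over $k$, with fibre class $F$.
Its generic fibre $C$ is a smooth curve of genus one over $K=k(t)$, and thus a torsor under its Jacobian $E$.
The \emph{index} $d$ is the positive generator of $F\cdot\NS(X)$.
We write $T\subset\PP^1$ for the open set over which $f$ is smooth, and $\rho$ for the Picard number of $X$.
For a field $L$ we put $\Gal_L=\Aut(\ov L|L)$.

Fix a divisor $H$ with $H\cdot F=d$, and define $\psi:C\to E$ and $\varphi_m:C\to C$ by
\[ \psi(x)=[d\,x-H|_C],\qquad \varphi_m(x)=x+m\,\psi(x)\qquad(m\geq0). \]
These maps extend to morphisms over $T$.
For $u\in E$ they satisfy
\begin{equation}\label{eq:phi}
\begin{gathered}
\psi(x+u)=\psi(x)+du,\qquad \varphi_m(x+u)=\varphi_m(x)+(1+md)u,\\
\psi\circ\varphi_m=(1+md)\,\psi.
\end{gathered}
\end{equation}

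A \emph{multisection} is an integral curve $R\subset X$ that dominates $\PP^1$.
It is the closure of a point $x\in C(\ov K)$, which is unique up to conjugation, and its \emph{degree} is $R\cdot F=[K(x):K]$.
We call $R$ \emph{torsion} if $\psi(x)$ has finite order.

\begin{prop}\label{prop:multiples}
Let $R$ be a rational multisection that is not torsion.
Then the curves $\varphi_m(R)$ form an infinite set of rational multisections of degree at most $R\cdot F$.
\end{prop}

\begin{proof}
The points $\varphi_m(x)$ are pairwise distinct and defined over $K(x)=k(R)$.
Their closures are rational by L\"uroth's theorem, and each closure contains only finitely many of them.
\end{proof}

To find such a multisection we use the following facts, which hold in every characteristic (see \cite[Section~2]{Tay20} and \cite[Chapters~11 and~18]{Huy16}).
\begin{enumerate}[(a)]
\item The Jacobian fibration $J\to\PP^1$ is a K3 surface of Picard number $\rho$.
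The class $[C]$ lies in the Tate--Shafarevich group $\Sha(E)\cong\Br(J)$, whose $\ell$-primary part is $(\QQ_\ell/\ZZ_\ell)^{22-\rho}$ for each prime $\ell\neq p$.
\item Every torsor in $\Sha(E)$ is the generic fibre of an elliptic K3 surface that is smooth over $T$.
Its index equals its order in $\Sha(E)$.
\item Every elliptic K3 surface has a rational multisection whose degree equals the index.
\end{enumerate}

We begin with isotrivial fibrations.
Choose $x_0\in C(\ov K)$ with $\psi(x_0)=0$.
By~\eqref{eq:phi}, the points of the torsion multisections are those of $x_0+E(\ov K)_{\rm tors}$.
If $f$ is isotrivial, then $E$ becomes constant over a finite separable extension of $K$, over which all its torsion points are rational.
Hence there is a finite Galois extension $L|K$ such that
\begin{equation}\label{eq:L}
\Gal_L\ \text{ fixes every point of }\ x_0+E(\ov K)_{\rm tors}.
\end{equation}

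\begin{prop}\label{prop:iso}
Assume that $f$ is isotrivial and that $\rho\leq21$.
Let $\ell>\max\{d,3\}$ be a prime that does not divide $p\,[L:K]$.
Then $f$ has a non-torsion rational multisection whose degree divides $d\ell$.
\end{prop}

\begin{proof}
Let $D$ be the smooth projective curve with function field $L$, and put $G=\Gal(L|K)$.
Let $V\subset H^1(K,E[\ell])$ be the subgroup of classes that vanish over every completion $K_v$.
Since $E$ has no place of multiplicative reduction, its component groups have order at most $4$, and so the groups $E(K_v)$ are $\ell$-divisible.
Therefore $V$ is the $\ell$-Selmer group.
It maps onto $\Sha(E)[\ell]$, which is non-zero by~(a).

As $\ell$ does not divide $|G|$, restriction to $L$ identifies
\[ V=\Hom\big(\pi_1(D),E[\ell]\big)^G=\big(H^1(D,\FF_\ell)\otimes E[\ell]\big)^G. \]
The cup product on $H^1(D,\FF_\ell)$ and the Weil pairing on $E[\ell]$ are alternating, non-degenerate and $G$-invariant.
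Their tensor product is a non-degenerate symmetric form.
It remains non-degenerate on the invariants, because $|G|$ is invertible in $\FF_\ell$.
Since $\ell$ is odd, there is a vector $a\in V$ with $a\cdot a\neq0$.
Every pure tensor is isotropic, so the homomorphism
\[ a:\Gal_L\longrightarrow E[\ell] \]
is surjective.

Let $C'$ be the twist of $C$ by a cocycle representing $a$.
Thus $C'(\ov K)$ is the set $C(\ov K)$ with the Galois action $\sigma*x=\sigma x+a_\sigma$.
The class of $C'$ lies in $[C]+\Sha(E)[\ell]$.
By (b) and (c), the corresponding K3 surface has a rational multisection $M$ whose degree divides $d\ell$.
Let $x\in C'(\ov K)$ be a point of $M$.

Choose $m\geq0$ such that $\ell$ divides $1+md$.
By~\eqref{eq:phi}, the map $\varphi_m$ is a $K$-morphism $C'\to C$.
It sends $M$ to a rational multisection $R\subset X$ whose degree divides $d\ell$.
Suppose that $R$ is torsion.
Then $\psi(x)$ is torsion, and by~\eqref{eq:L} the orbit of $x$ under the twisted action of $\Gal_L$ equals $x+E[\ell]$.
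So $M$ has degree at least $\ell^2>d\ell$, a contradiction.
\end{proof}

If $\rho=22$, that is, if $X$ is supersingular, then there are no twists of order prime to $p$.
Here we rely on the known cases of Artin's unirationality conjecture.
A supersingular K3 surface is unirational if $p=2$ \cite{RS78}, if its Artin invariant is at most $9$ \cite[Theorem~A]{Zou26}, or if it has an elliptic fibration with supersingular generic fibre \cite[Theorem~B]{Zou26}.

\begin{prop}\label{prop:ss}
If $f$ is isotrivial and $\rho=22$, then $X$ is unirational.
\end{prop}

\begin{proof}
Choose a Galois cover $D\to\PP^1$, with group $G$ and function field $L$, over which $E$ becomes a constant curve $E_0$.
By the results just quoted it suffices to show that $E_0$ is supersingular.

Suppose that $E_0$ is ordinary.
Then the flat cohomology group
\[ H^1(D,E_0[p])\cong H^1(D,\ZZ/p)\oplus\Pic(D)[p] \]
is finite, and hence so is its quotient $H^1(D,E_0)[p]=\Sha(E_L)[p]$.
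The kernel of $\Sha(E)\to\Sha(E_L)$ lies in $H^1(G,E(L))$.
This group is finite too, since $E(L)$ is an extension of a finitely generated group by the divisible group $E_0(k)$, whose $|G|$-torsion is finite.
So $\Br(J)[p]$ is finite.
But the Brauer group of a supersingular K3 surface is infinite and killed by $p$ (see \cite{Art74} and \cite[Section~2.3]{Zou26}).
\end{proof}

\begin{thm}\label{thm:A}
Let $f:X\to\PP^1$ be an elliptic fibration on a K3 surface over $k$.
Then $X$ is unirational or $f$ has a non-torsion rational multisection.
In both cases $X$ contains infinitely many rational curves.
\end{thm}

\begin{proof}
If $f$ is isotrivial, the first assertion follows from Propositions~\ref{prop:iso} and~\ref{prop:ss}.
Otherwise $X$ contains infinitely many rational curves by \cite[Theorem~1.1]{Tay20}, and only finitely many of them lie in fibres.
By a theorem of Levin \cite{Lev68}, the torsion of non-isotrivial elliptic curves over a rational function field $k(u)$ has bounded order.
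So for torsion rational multisections there are only finitely many possibilities for $\psi(x)$, and hence for $x$.
This proves the first assertion, and the second follows from Proposition~\ref{prop:multiples}.
\end{proof}

A K3 surface with $\rho\geq5$ has a genus one fibration, by Meyer's theorem on indefinite quadratic forms.
If this fibration is quasi-elliptic, then the surface is unirational \cite{RS81}.
Thus we get

\begin{cor}
In every characteristic $p>0$, a K3 surface of Picard number at least $5$ contains infinitely many rational curves.
\end{cor}

\section{Rational curves through prescribed points}\label{sec:points}

In this section $k=\ov\FF_p$, so every $k$-point of an elliptic curve has finite order.
We use two facts about a non-isotrivial elliptic curve $E$ over a global function field $L_0$ of characteristic $p$.
\begin{enumerate}[(a)]\setcounter{enumi}{3}
\item (Igusa \cites{Igu59,Igu68}) For $\ell\neq p$ the image of the geometric Galois group $\Gal_{kL_0}$ in $\Aut(T_\ell E)$ is open in $\SL_2(\ZZ_\ell)$, and it equals $\SL_2(\ZZ_\ell)$ for almost all $\ell$.
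Its image in $\Aut(T_pE)=\ZZ_p^*$ is open.
\item (Lang--N\'eron; Ghioca \cite{Ghi10}) The groups $E(kL_0)$ and $E(L_0^{\rm perf})$ are finitely generated.
\end{enumerate}
Here $L_0^{\rm perf}$ is the perfect closure, and all Tate modules are formed with geometric points.

Our first task is to produce a second fibration.
Recall that every primitive isotropic class in $\NS(X)$ is equivalent, under the Weyl group and a sign, to the fibre class of a genus one fibration \cite{RS81}.

\begin{prop}\label{prop:lattice}
Let $F\in\NS(X)$ be a primitive isotropic class with $F\cdot\NS(X)=d\,\ZZ$.
If there is a class $H$ with $H\cdot F=d$ and $H^2\not\equiv-2\pmod{2d}$, then $X$ has two genus one fibrations with different fibre classes.
\end{prop}

\begin{proof}
We may assume that $F$ is a fibre class.
The classes $H$ and $F$ span a primitive sublattice.
Write $H^2=2e$ and $c=\gcd(d,e)$.
The class $F'=(dH-eF)/c$ is primitive and isotropic, with $F'\cdot F>0$.
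Reflections in roots do not change $F$ modulo $d\NS(X)$.
So if $F'$ were in the Weyl orbit of $F$, then $F'\equiv F$ modulo $d\NS(X)$.
This would force $c=1$ and $e\equiv-1\pmod d$.
\end{proof}

\begin{prop}\label{prop:second}
Let $f:X\to\PP^1$ be an elliptic K3 surface that is not unirational.
Then there is a torsor $C'\in\Sha(E)$, with a non-constant $K$-morphism $C'\to C$, whose K3 surface has two genus one fibrations with different fibre classes.
\end{prop}

\begin{proof}
If $\rho=22$, then $p$ is odd and the Artin invariant is $10$.
In this case $d=p$ and there is an isotropic class $H$ with $H\cdot F=p$ \cite[Section~2.1]{Zou26}, so we may take $C'=C$.

Let $\rho\leq21$.
Choose a prime $\ell\geq5$ not dividing $pd$, and a class $\alpha\in\Sha(E)$ of order $\ell$.
The torsors $C_1$ and $C_2$ with classes $[C]+\alpha$ and $[C]+2\alpha$ have index $d\ell$.
Both map onto $C$, through multiplication by an integer that is $1$ modulo $d$ and $0$ modulo $\ell$.
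Let $X_1$ and $X_2$ be their K3 surfaces, let $F_1$ be the fibre class of $X_1$, and choose $H_1$ with $H_1\cdot F_1=d\ell$.
By Proposition~\ref{prop:lattice} we are done unless $H_1^2\equiv-2\pmod{2d\ell}$.

Assume this congruence, and choose $n$ with $n\equiv1\pmod d$ and $n\equiv2\pmod\ell$.
Then $C_2=\Pic^n(C_1)$, and $X_2$ is the fine moduli space of stable sheaves on $X_1$ with Mukai vector $v=(0,F_1,n)$, for a generic polarization.
By Mukai's theory, which is valid in positive characteristic (see \cite[Chapters~10, 11 and~16]{Huy16} and \cite{LO15}), we have
\[ \NS(X_2)\cong v^\perp/\ZZ v,\qquad v^\perp\subset\ZZ\oplus\NS(X_1)\oplus\ZZ, \]
for the pairing $(r,c,s)\cdot(r',c',s')=cc'-rs'-r's$.
A vector $(r,c,s)\in v^\perp$ satisfies $c\cdot F_1=rn$, so $d\ell$ divides $r$.
Therefore the classes
\[ F_2=(0,0,-1),\qquad H_2=(d\ell,nH_1,0) \]
satisfy $H_2\cdot F_2=d\ell$ and $F_2\cdot\NS(X_2)=d\ell\,\ZZ$, and $F_2$ is primitive and isotropic.
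Since $H_2^2=n^2H_1^2\equiv-8\not\equiv-2\pmod\ell$, Proposition~\ref{prop:lattice} applies to $X_2$.
\end{proof}

Next we show that the multiples of a curve with respect to one fibration are highly independent with respect to the other.
The Fourier estimate in the proof goes back to Hindry--Silverman \cite{HS90} (see also \cite{BP05}).

\begin{prop}\label{prop:rank}
Let $f,g:X\to\PP^1$ be elliptic fibrations with different fibre classes $F$ and $F'$, and assume that $f$ is not isotrivial.
Let $R_1,R_2,\dots$ be distinct multisections of $f$ such that $R_m\cdot F'$ is bounded.
Assume that $X$, $f$ and all $R_m$ are defined over one finite field $\FF_q$.
If $x_m\in C(\ov K)$ is a point of $R_m$, then the points $\psi(x_m)$ generate a group of infinite rank.
\end{prop}

\begin{proof}
The class $F+F'$ is big, and there are only finitely many curves of bounded degree over $\FF_q$.
Hence $[K(x_m):K]=R_m\cdot F$ tends to infinity.
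We view $g$ as a non-constant function on $C$.
Then the Weil height of $g(x_m)\in\ov K$ satisfies
\begin{equation}\label{eq:small}
h\big(g(x_m)\big)=\frac{R_m\cdot F'}{R_m\cdot F}\longrightarrow0.
\end{equation}

Suppose that the rank is finite.
Then there is a finite normal extension $L_0|\FF_q(t)$ over which $E$ is semistable and $C$ can be identified with $E$, such that every $x_m$ has a non-zero multiple in $E(L_0)$.
Put $L=kL_0$, and let $Z_m$ be the orbit of $x_m$ under $\Gal_L$.
Any two conjugates of $x_m$ over $L_0$ differ by a torsion point.

We claim that $|Z_m|\to\infty$.
Otherwise we may pass to a subsequence on which $|Z_m|$ is bounded.
Since $L|K$ is normal and $R_m$ is geometrically integral, the number of conjugates of $x_m$ over $\FF_q(t)$ is bounded as well.
The differences of its conjugates over $L_0$ are then torsion points with Galois orbits of bounded size.
By (d) they are killed by an integer $n\geq1$ independent of $m$.
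So $nx_m\in E(L_0^{\rm perf})$, and by (e) all these points are defined over one finite extension of $L_0$.
This bounds the degree of $x_m$, a contradiction.

For a place $w$ of $L$ let $\lambda_w$ be the local N\'eron function \cite[Chapter~VI]{Sil94}.
It is non-negative if $E$ has good reduction at $w$.
Otherwise the Tate uniformization $E(\ov L_w)=\ov L_w^{\,*}/q_w^{\ZZ}$ defines a homomorphism $r_w:E(\ov L_w)\to\RR/\ZZ$, $u\mapsto w(u)/w(q_w)$, and
\[ \lambda_w(z)\geq\tfrac12\,w(q_w)\,B_2\big(r_w(z)\big),\qquad
B_2(r)=\frac1{2\pi^2}\sum_{\nu\neq0}\frac{e^{2\pi i\nu r}}{\nu^2}. \]
Torsion points have canonical height zero, so the sum of $\lambda_w(x-y)$ over all places $w$ and all pairs $x\neq y$ in $Z_m$ vanishes.
As $B_2(0)=1/6$, we obtain
\[ \sum_{w\text{ bad}}\frac{w(q_w)}{2\pi^2}\sum_{\nu\neq0}\frac1{\nu^2}
\Big|\sum_{x\in Z_m}e^{2\pi i\nu r_w(x)}\Big|^2\leq\frac{|Z_m|}6\sum_{w\text{ bad}}w(q_w). \]
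Fix a bad place $w$; there is one because $E$ is not isotrivial.
By Weyl's criterion, the values $r_w(x)$, $x\in Z_m$, become equidistributed in $\RR/\ZZ$.

Choose a closed interval $I\subset\RR/\ZZ$ of positive length such that the annulus $r_w^{-1}(I)$ contains no zero or pole of $g$.
On this annulus $g$ is a Laurent series $\sum a_nu^n$ with one strictly dominant term.
If this term is $a_0$ and $w(a_0)=0$, then $w(g-c)$ has a positive lower bound on the annulus, where $c\in k$ is the residue of $a_0$.
Otherwise, after shrinking $I$, the same is true of $w(g)$ or of $-w(g)$.
Thus one of the functions $g'\in\{g,\,1/g,\,1/(g-c)\}$ satisfies $w(g')\leq-\delta<0$ on $r_w^{-1}(I)$.
Consequently
\[ h\big(g(x_m)\big)=h\big(g'(x_m)\big)\geq\frac{\delta}{[L:K]}\cdot
\frac{|\{x\in Z_m: r_w(x)\in I\}|}{|Z_m|}. \]
The right-hand side has a positive limit, which contradicts~\eqref{eq:small}.
\end{proof}

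We now turn to the arithmetic input.
In the next two propositions $B$ is a smooth geometrically connected curve over a finite field $\FF_q$, and $\cE\to B$ is a non-isotrivial family of ordinary elliptic curves, with generic fibre $E$ over $L_0=\FF_q(B)$.
We are also given an elliptic curve $A$ over $\FF_q$, a non-constant morphism $\iota:B\to A$, and $\ZZ$-linearly independent sections $U_1,\dots,U_N\in\cE(B)$.
We regard
\[ s=(\iota,U_1,\dots,U_N) \]
as a section of the abelian scheme $\cA=A\times\cE^N$ over $B$.
The following statement is modelled on a theorem of Pink \cite{Pin04} for number fields.

\begin{prop}\label{prop:small}
Let $S$ be a finite set of primes.
There are a power $q_1$ of $q$, an integer $n_1\geq1$, and a finite \'etale cover $B'\to B\otimes\FF_{q_1}$ with $B'$ geometrically connected, such that the following assertions hold.
\begin{enumerate}[\upshape (i)]
\item If $n\equiv1\pmod{n_1}$ and $b\in B'(\FF_{q_1^n})$, then no prime of $S$ divides the order of $s(b)$.
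\item The cover is geometrically Galois, and its group has no quotient $\PSL_2(\FF_\ell)$ with $\ell\geq7$ and $\ell\notin S$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\Lambda=\prod_{\ell\in S}T_\ell\cA$.
A compatible system of division points of $s$ defines a continuous cocycle $c:\pi_1(B)\to\Lambda$.
This also works for $\ell=p$: since $\cE$ is ordinary, the schemes of division points are radicial over finite \'etale $B$-schemes.
Let $\Gamma$ and $\Pi$ be the image and the kernel of the action of $\pi_1(B)$ on $\Lambda$.
We first show that the closed subgroup $W=c(\Pi)$ is open in $\Lambda$.

The group $\Gamma$ has an open subgroup that is a product of pro-$\ell$ groups, one for each factor of $\Lambda$.
So by (d) it contains an open subgroup $\Gamma_1$ of $\prod_{\ell\in S\setminus\{p\}}\SL(T_\ell E)$, which acts trivially on $T_pE$ and on the Tate modules of $A$.
Take a sufficiently divisible power of the Frobenius element of a closed point of $B$.
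Multiplying it by an element of $\Gamma_1$, we get an element $z\in\Gamma$ that acts as a scalar $q^r$, $r>0$, on $T_\ell E$ for each $\ell\in S\setminus\{p\}$.
On the remaining factors $\Gamma$ acts through abelian groups, so $z$ is central.
By the Riemann hypothesis for elliptic curves, $1$ is not an eigenvalue of $z$.
The identity $(z-1)c'(\sigma)=(\sigma-1)c'(z)$ then shows that every cocycle $c'$ of $\Gamma$ with values in a quotient of $V_\ell\cA=T_\ell\cA\otimes\QQ_\ell$ is a coboundary.

Suppose that $W$ is not open.
Then for some $\ell\in S$ it spans a proper $\Gamma$-submodule of the semisimple module $V_\ell A\oplus(V_\ell E)^N$.
By (d), the module $V_\ell E$ is absolutely simple and does not occur in $V_\ell A$.
Hence $W$ is killed either by a non-zero quotient map $\lambda$ of $V_\ell A$, or by a non-zero map $\lambda=(\lambda_j)\in\ZZ_\ell^N$ from $(V_\ell E)^N$ to $V_\ell E$.
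The cocycle $\lambda\circ c$ factors through $\Gamma$ and is therefore a coboundary.
In the first case it vanishes on $\pi_1(B_k)$.
This is impossible, as $\iota$ maps $\pi_1(B_k)$ onto an open subgroup of $\pi_1(A_k)$.
In the second case $\sum\lambda_jU_j$ has a torsion image under the Kummer map
\[ E(L_0^{\rm perf})\otimes\ZZ_\ell\longrightarrow H^1(\Gal_{L_0},T_\ell E). \]
This map is injective by (e), so we contradict the independence of the $U_j$.

Since $W$ is open, some positive power $\gamma_0$ of a Frobenius element satisfies $c(\gamma_0)\in W$.
Choose $\tau\in\Pi$ with $c(\tau)=-c(\gamma_0)$, and put $\gamma=\tau\gamma_0$.
Then $c(\gamma)=0$, and $\gamma-1$ is injective on $\Lambda$.
So $\gamma$ fixes the chosen division points of $s$, and the $S$-primary torsion points fixed by $\gamma$ are killed by an integer $a$ composed of primes of $S$.
Put $a'=a\prod_{\ell\in S}\ell$.

Let $Y\to B$ be the smallest connected Galois cover that splits the Galois sets $\cA[a']$ and $[a]^{-1}(s)$, and let $n_1$ be its degree.
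Choose $q_1$ such that the $q_1$-Frobenius permutes the geometric components of $Y$ in the same way as $\gamma$.
Let $B'$ be a component of the twist of $Y\otimes\FF_{q_1}$ by $\gamma$.
It is geometrically connected, and for $Q=q_1^n$ with $n\equiv1\pmod{n_1}$, the points $b\in B'(\FF_Q)$ lie over points of $B$ whose Frobenius in $Y$ is $\gamma$.
For such a point $s(b)\in a\cA_b(\FF_Q)$, and the $S$-primary part of $\cA_b(\FF_Q)$ is killed by $a$.
This proves (i).

The composition factors of the geometric Galois group are cyclic, or they are subquotients of $\mathrm{GL}_2(\FF_{\ell'})$ with $\ell'\in S$.
By Dickson's classification, the non-cyclic ones are isomorphic to $\PSL_2(\FF_{\ell'})$ or to the alternating group $A_5$.
This proves (ii).
\end{proof}

\begin{prop}\label{prop:sieve}
Let $V_1,\dots,V_N\in\cE(B)$ be a second family of $\ZZ$-linearly independent sections, and let $M\geq1$ be an integer.
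Then there is a point $b\in B(k)$ such that the order of $\iota(b)$ is prime to $M$, and such that
\[ U_j(b)\in\ZZ\cdot MV_j(b) \]
for all indices $j$ with at most $84$ exceptions.
\end{prop}

\begin{proof}
After passing to a cover of $B$ and enlarging $q$, we may assume that $E$ is semistable.
Let $S$ be a finite set of primes that contains the divisors of $pM$ and all primes up to $10N$.
By (d) and (e) we may enlarge $S$ so that, for $\ell\notin S$, the geometric monodromy group of $E[\ell]$ is $\SL_2(\FF_\ell)$ and no $V_j$ lies in $\ell E(kL_0)$.

Let $\ell\notin S$.
The module $E[\ell]$ is simple and $H^1(\SL_2(\FF_\ell),E[\ell])=0$.
Hence the geometric monodromy group of $[\ell]^{-1}(V_j)$ is $E[\ell]\rtimes\SL_2(\FF_\ell)$.
Its only simple quotient is $\PSL_2(\FF_\ell)$, so it does not shrink when we pass to the curve $B'$ of Proposition~\ref{prop:small}.
By semistability the inertia groups at the boundary act through $\ell$-groups, and so the covers of $B'$ that occur below are tame.
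By the Hurwitz formula and Weil's bound, a tame geometrically connected cover of $B'$ of degree $m$ has at most $Q+O(m\sqrt Q)$ points over $\FF_Q$.
The implied constants in this proof are independent of $Q$ and $\ell$.

Let $Q=q_1^n$, where $n\equiv1\pmod{n_1}$ is large.
From the $Q+O(\sqrt Q)$ points $b\in B'(\FF_Q)$ we discard those of the following three kinds.

First, we discard $b$ if $\cE_b[\ell]\subset\cE_b(\FF_Q)$ for some $\ell\notin S$.
In this case $\ell$ divides $Q-1$, which leaves $O(\log Q)$ primes.
The bases of $\cE[\ell]$ with a given Weil pairing form a geometrically connected cover of degree $\ell(\ell^2-1)$, in which $b$ splits completely.
So each such $\ell$ accounts for at most $Q/(\ell(\ell-1))+O(\sqrt Q)$ points.

Second, we discard $b$ if some $\ell\notin S$ with $\ell\leq Q^{1/7}$ divides $|\cE_b(\FF_Q)|$ and $V_j(b)\in\ell\cE_b(\FF_Q)$ for some $j$.
The pairs $(e,y)$ with $e\neq0$, $\ell e=0$ and $\ell y=V_j$ form a geometrically connected cover of degree less than $\ell^4$.
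It has at least $\ell(\ell-1)$ rational points over $b$.
So each pair $(\ell,j)$ accounts for at most $Q/(\ell(\ell-1))+O(\ell^2\sqrt Q)$ points.
Altogether, the first two steps remove at most
\[ (N+1)\,Q\sum_{\ell>10N}\frac1{\ell(\ell-1)}+O(Q^{13/14})\leq\frac Q5+O(Q^{13/14}) \]
points.

Third, following \cite{GM86}, we discard $b$ if some thirteen of the points $V_j(b)$ generate a group of order at most $4Q^{6/7}$.
By the pigeonhole principle, a non-trivial combination of these thirteen sections, with coefficients of absolute value at most $h=(4Q^{6/7})^{1/13}$, then vanishes at $b$.
There are $O(h^{13})$ such combinations.
Each of them is a non-zero section of canonical height $O(h^2)$, and therefore has $O(h^2)$ zeros.
So this step removes $O(h^{15})=O(Q^{90/91})$ points.

For large $Q$ some point $b$ remains.
The integer $|\cE_b(\FF_Q)|\leq4Q$ has at most seven prime divisors $\ell>Q^{1/7}$.
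By the third step, for each of them at most twelve of the points $V_j(b)$ lie in $\ell\cE_b(\FF_Q)$.
This excludes at most $84$ indices.
Let $j$ be any other index, and let $\ell\notin S$ be a prime divisor of $|\cE_b(\FF_Q)|$.
The Sylow $\ell$-subgroup of $\cE_b(\FF_Q)$ is cyclic by the first step, and it is generated by the $\ell$-component of $V_j(b)$.
Thus $\ZZ\cdot MV_j(b)$ contains all points of $\cE_b(\FF_Q)$ whose order has no prime divisor in $S$.
We conclude by Proposition~\ref{prop:small}~(i).
\end{proof}

It remains to combine the two fibrations.

\begin{thm}\label{thm:B}
Let $X$ be a K3 surface over $k=\ov\FF_p$ that is unirational or admits a non-isotrivial elliptic fibration $f$.
Then there are a model of $X$ over a finite field $\FF_q$ and an open subset $U\subset X$, whose complement is a finite union of rational curves, such that every finite subset of $U(k)$ lies on a geometrically integral rational curve defined over $\FF_q$.
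In particular, every point of $X(k)$ lies on a rational curve.
\end{thm}

\begin{proof}
If $X$ is unirational, then over some $\FF_q$ it is the image of a smooth projective $\FF_q$-rational surface.
The latter satisfies weak approximation over $\FF_q(t)$, so any finite set of its closed points lies in the image of an $\FF_q$-morphism from $\PP^1$.
We may thus take $U=X$.

Assume that $X$ is not unirational, and let $X'$ be the K3 surface of the torsor $C'$ in Proposition~\ref{prop:second}.
The map $X'\dashrightarrow X$ is a finite surjective morphism over $T$, and the singular fibres of $f$ are unions of rational curves.
So the theorem for $X'$ implies the theorem for $X$.
As $X'$ is not unirational, it has no quasi-elliptic fibration.
We may therefore assume that $X$ has a second elliptic fibration $g$.
We write $d'$, $\psi'$ and $\varphi'_m$ for its index and for the associated maps of Section~\ref{sec:multi}.

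By Theorem~\ref{thm:A}, the fibration $g$ has a non-torsion rational multisection $R$.
Choose $\FF_q$ such that $X$, $f$, $g$, $\psi$, $\psi'$ and $R$ are defined over $\FF_q$.
Let $U$ be the union of the smooth fibres of $g$.
Given $P_1,\dots,P_r\in U(k)$, let $A_i$ be the fibre of $g$ through $P_i$, viewed as an elliptic curve with origin $P_i$.
On $A_i$ we have
\begin{equation}\label{eq:fibre}
\varphi'_m(y)=(1+md')\,y+m\,c_i,\qquad c_i=\psi'(P_i).
\end{equation}
Put $M_0=d'\prod_i\ord(c_i)$.

By induction on $i=0,\dots,r$ we construct points $Q_1,\dots,Q_i$, and a set $\Sigma_i\subset C(\ov K)$ of at least $85(r-i)+1$ points, with the following properties.
\begin{enumerate}[(1)]
\item Each $Q_\nu$ lies in $A_\nu\cap f^{-1}(T)$, and its order in $A_\nu$ is prime to $M_0$.
\item The points $\psi(x)$, $x\in\Sigma_i$, are $\ZZ$-linearly independent.
\item The closure of each $x\in\Sigma_i$ is a rational curve defined over $\FF_q$ that contains $Q_1,\dots,Q_i$.
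\end{enumerate}
The set $\Sigma_0$ exists by Propositions~\ref{prop:multiples} and~\ref{prop:rank}, applied to the curves $\varphi'_m(R)$.

Let $i<r$ and $\Sigma_i=\{x_1,\dots,x_N\}$.
The curve $A_{i+1}$ is a multisection of $f$; let $y\in C(\ov K)$ be one of its points.
Put $U_j=y-x_j$ and $V_j=\psi(x_j)$.
Since $dU_j=\psi(y)-V_j$, the $U_j$ become independent after we omit one index.
Choose a smooth curve $B$ dominating $T$, over which $y$ and the $x_j$ are sections and all fibres are ordinary.
The section $y$ is a non-constant morphism $\iota:B\to A_{i+1}$.
All these data are defined over some finite field, so we may apply Proposition~\ref{prop:sieve} with
\[ M=M_0\prod_{\nu\leq i}\ord\big(\psi(Q_\nu)\big). \]
We obtain a point $b\in B(k)$ and, for at least $N-85$ indices $j$, a multiple $m_j\geq0$ of $M$ such that
\[ y(b)=x_j(b)+m_j\,\psi\big(x_j(b)\big)=\varphi_{m_j}\big(x_j(b)\big). \]
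Put $Q_{i+1}=y(b)$, and let $\Sigma_{i+1}$ consist of the points $\varphi_{m_j}(x_j)$.
Property (1) holds by the choice of $b$, and (2) follows from~\eqref{eq:phi}.
Property (3) holds because $\varphi_{m_j}$ is defined over $\FF_q$ and fixes $Q_1,\dots,Q_i$.
This completes the induction.

We have found a rational curve $R'$ over $\FF_q$ through $Q_1,\dots,Q_r$.
It meets a smooth fibre of $g$, so it is a multisection of $g$.
By (1) there is an integer $m\geq0$ with
\[ m\equiv0\pmod{M_0},\qquad 1+md'\equiv0\pmod{\textstyle\prod_i\ord(Q_i)}. \]
By~\eqref{eq:fibre} we have $\varphi'_m(Q_i)=P_i$ for each $i$.
Hence the rational curve $\varphi'_m(R')$, which is defined over $\FF_q$, contains $P_1,\dots,P_r$.
\end{proof}

A supersingular K3 surface has a genus one fibration.
If the surface is not unirational, then this fibration is elliptic, and it is not isotrivial by Proposition~\ref{prop:ss}.
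This gives the following statement, which includes the surfaces of Artin invariant $10$, whose unirationality is unknown in general.

\begin{cor}
The conclusion of Theorem~\ref{thm:B} holds for every supersingular K3 surface over $\ov\FF_p$.
\end{cor}

\section{A pencil of supersingular cubics in characteristic 3}

In this section we look at a fibration of the kind singled out in \cite{Tay20}.
Let $k$ be an algebraically closed field of characteristic $3$, and let $f:X\to\PP^1$ be the relatively minimal elliptic surface with generic fibre
\[ E:\quad y^2=x^3-x+t^{11}. \]
The fibres over the affine line are smooth, and they are isomorphic to the supersingular cubic $E_0:y^2=x^3-x$.
In the coordinate $s=1/t$ the equation becomes
\[ y^2=x^3-s^8x+s. \]
Hence $X$ is a K3 surface whose only singular fibre is a cuspidal cubic.

\begin{prop}
The surface $X$ has Picard number $2$, and $f$ is its only genus one fibration.
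For every prime $\ell\geq5$ it contains a rational multisection of degree $\ell$.
\end{prop}

\begin{proof}
Over the cyclic cubic cover $D:u^3-u=t^{11}$, the substitution $x\mapsto x-u$ transforms $E$ into $E_0$.
Over $\FF_{3^5}$ the Frobenius eigenvalues of $D$ are, up to sign, Gauss sums for characters of order $11$.
The cosets of the subgroup generated by $3$ in $(\ZZ/11)^*$ are $\{1,3,4,5,9\}$ and $\{2,6,7,8,10\}$, with sums $22$ and $33$.
By Stickelberger's theorem the Newton slopes of $D$ are therefore $2/5$ and $3/5$.
As $E_0$ has slope $1/2$, every morphism $D\to E_0$ is constant, and so $E(K)$ is a torsion group.

The Shioda--Tate formula now gives $\rho=2$.
So $\NS(X)$ is the hyperbolic plane spanned by the fibre and the zero section, and $F$ is its only primitive nef isotropic class.

Finally we apply Proposition~\ref{prop:iso} with $d=1$ and $L=k(D)$, taking for $H$ the zero section.
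For each prime $\ell\geq5$ we get a non-torsion rational multisection of degree $1$ or $\ell$.
Since all sections are torsion, its degree is $\ell$.
\end{proof}

\end{document}
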